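\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,top=3cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{rmk}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}

\title{Arbitrarily slow convergence to equilibrium for the hard-sphere Boltzmann equation on the torus.}
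\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Boltzmann equation for hard spheres in the three-dimensional periodic box. Its spatially homogeneous solutions relax exponentially fast, with constants fixed by the conserved quantities. Exponential relaxation is also known for inhomogeneous solutions, under bounds which are uniform in space. We prove that without such bounds there is no rate at all. Given any function $\omega$ tending to zero, we construct a global solution which conserves mass, momentum and energy, starts arbitrarily close to a Maxwellian in relative entropy, and converges to its equilibrium in $L^1$ more slowly than $\omega$. We also construct global strong solutions, with smooth data of uniformly small entropy, which stay at a fixed distance from equilibrium for arbitrarily long times. The energy is stored in nested cylindrical beams, each of which screens the following ones from the surrounding gas.
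\end{abstract}

\section*{Introduction}

\paragraph{Model.} Let $\TT^3=\RR^3/\mathbb{Z}^3$. The density $f(t,x,v)\geq0$ of a dilute gas of hard spheres solves
\begin{equation}\label{Boltz}
\partial_tf+v\cdot\nabla_xf=Q^+(f,f)-fL[f]\quad\text{in }\RR_+\times\TT^3\times\RR^3,\qquad f|_{t=0}=f_0,
\end{equation}
where
\[
Q^+(F,G)(v)=\frac1{4\pi}\int_{\RR^3\times\Sp^2}|v-v_*|F(v')G(v_*')\,d\varsigma\,dv_*,\qquad L[F](v)=\int_{\RR^3}|v-v_*|F(v_*)\,dv_*,
\]
and $v',v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\varsigma$. We set $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $\jp v=(1+|v|^2)^{1/2}$. The relative entropy is
\[
\cH(f)=\int_{\TT^3\times\RR^3}\Big(f\ln\frac fM-f+M\Big)\,dv\,dx .
\]
We call $f_\infty$ the Maxwellian, independent of $x$, with the same mass, momentum and energy as $f_0$.

\paragraph{Physical motivations.} The $H$-theorem predicts that $f(t)$ tends to $f_\infty$. The only quantities known to be controlled for general solutions are the mass, the energy and the entropy, and one would like them to determine the relaxation time. Hard spheres look like the most favourable case, since a particle collides more often when it is faster. Two questions arise.
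\begin{enumerate}[i)]
\item Is there a rate for $\|f(t)-f_\infty\|_{L^1}$ which depends only on bounds for the mass, the energy and the entropy, at least for strong solutions?
\item If the constant is allowed to depend on the solution, is there a rate, however slow, shared by all the solutions which converge to $f_\infty$?
\end{enumerate}
We refer to \cite{DMV} for the history of quantitative versions of the $H$-theorem.

\paragraph{The homogeneous equation.} When $f$ does not depend on $x$, both answers are positive. Exponential convergence was obtained by Arkeryd \cite{Ark} and made constructive by Mouhot \cite{Mou}. Lu and Mouhot \cite{LM} proved it for all conservative measure solutions, with constants depending only on the mass, momentum and energy. Slow convergence does occur for Maxwell molecules and soft potentials, where fast particles are not thermalized faster than the others: see Bobylev \cite{Bob}, Carlen and Lu \cite{CL}, and Carlen, Carvalho and Lu \cite{CCL}.

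\paragraph{Known results for the inhomogeneous equation.} The renormalized solutions of DiPerna and Lions \cite{DL89,DL91} approach Maxwellians along subsequences of times, by compactness arguments of Desvillettes \cite{Des} and Lions \cite{Lio} which give no rate. Desvillettes and Villani \cite{DV} obtained the rate $O(t^{-\infty})$ under uniform assumptions of smoothness, decay and positivity, and Gualdani, Mischler and Mouhot \cite{GMM} made it exponential for hard spheres. Smoothness was recently removed from the assumptions. He, Jiang, Kim, Lee and Park \cite{HJKLP} derive exponential convergence, for data in a weighted $L^\infty$ space, from a uniform weighted $L^1_vL^\infty_x$ bound. Lee \cite{Lee} obtains constructive rates from pointwise upper and lower bounds. Data of large amplitude are treated by Duan, Huang, Wang and Yang \cite{DHWY}, under a smallness condition which depends on the amplitude. All these results use a bound which is uniform in $x$. To our knowledge, questions i) and ii) were open.

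\paragraph{Hypotheses and main results.} We answer both questions negatively, arbitrarily close to equilibrium. For $\eps>0$, let $\mathcal{B}_\eps$ be the set of all $f_0\geq M$ such that
\[
\cH(f_0)+\int_{\TT^3\times\RR^3}\jp v^2(f_0-M)\,dv\,dx\leq\eps .
\]

\begin{thm}\label{ThmSlow}
Let $\eps>0$ and let $\omega:\RR_+\to\RR_+$ tend to $0$ at infinity. There exist $f_0\in\mathcal{B}_\eps$ and a renormalized solution $f\in C(\RR_+;L^1)$ of \eqref{Boltz} such that
\[
\lim_{t\to\infty}\|f(t)-f_\infty\|_{L^1}=0,\qquad\text{and}\qquad\|f(t)-f_\infty\|_{L^1}\geq\omega(t)\quad\text{for all $t$ large enough.}
\]
This solution conserves the total mass, momentum and energy and satisfies the entropy inequality. Both collision terms belong to $L^1([0,T]\times\TT^3\times\RR^3)$ for all $T$.
\end{thm}

By a \emph{strong solution} on $[0,T]$ we mean a function $f\geq0$ which, for almost every $v$, is continuous in $(t,x)$ and solves \eqref{Boltz} along every characteristic, and such that $\sup_{t\leq T,\,x}f(t,x,\cdot)$ has finite moments of all orders. For the data of the next theorem, strong solutions are unique, bounded on bounded time intervals, and conservative (Proposition \ref{PropLocal}).

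\begin{thm}\label{ThmStrong}
For all $\eps>0$ there is $c_\eps>0$ with the following property. For all $T>0$ there exists $f_0\in\mathcal{B}_\eps$, with $f_0-M\in C_c^\infty(\TT^3\times\RR^3)$, whose strong solution is global and satisfies
\[
\|f(t)-f_\infty\|_{L^1}\geq c_\eps\qquad\text{for all }t\in[0,T].
\]
\end{thm}

\begin{rmk}
By the Csisz\'ar--Kullback--Pinsker inequality, the entropy relative to $f_\infty$ has no decay rate either. Moreover, by \eqref{Survival} below, every moment of order larger than $2$ of the solution of Theorem \ref{ThmSlow} is infinite at all times. Homogeneous solutions gain all moments instantaneously \cite{Wen}.
\end{rmk}

\begin{rmk}
The datum of Theorem \ref{ThmSlow} lies in $L^{65/64}$, but it is unbounded. In Theorem \ref{ThmStrong}, the $L^\infty$ norm of $f_0$ grows with $T$. There is therefore no conflict with the conditional results above. We do not claim uniqueness in Theorem \ref{ThmSlow}, and we say nothing about the rate for a fixed bounded datum with Gaussian decay.
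\end{rmk}

\paragraph{Proof strategy.} We add to $M$ a sequence of thin coaxial hollow cylinders, called \emph{shields}. The $k$-th one has radius $R_k$ and mass $\tau$ per unit area, where $\tau$ is a small fixed number. Its particles move along the axis, all with nearly the same speed $V_k$. We take $R_k\downarrow0$ and $V_k\uparrow\infty$. As long as a shield survives, its energy, of order $\tau R_kV_k^2$, is missing from the rest of the gas. As in \cite{CCL}, this gives a lower bound on $\|f(t)-f_\infty\|_{L^1}$.

The following heuristic explains why the shields survive. For a particle of speed $|v|\ll V_k$, the $k$-th shield has optical depth of order $\tau V_k/|v|$, so it is opaque. The two products of a collision have speeds of order $V_k$, and for them the depth is of order $\tau$, so they escape. Call \emph{fluence} the time integral of the transverse particle flux. An isotropic fluence $\Phi$ brings $\Phi/\pi$ particles onto each unit of area. The shield thus stops a fluence $\pi\tau$ before it is used up. In exchange it emits $4\pi R_k\tau$ particles per unit length, which produce a fluence $2\tau$ on the axis. Since $2<\pi$, each shield lowers by a fixed amount the fluence received by the next ones, and the $k$-th one lasts for a time proportional to $k$. Proposition \ref{PropShield} is the rigorous form of this computation. In it, isotropy is replaced by the invariance of the torus under a quarter turn.

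We must also control the gas while the shields release their energy, uniformly in the $V_k$. We work in $L^1_vL^\infty_x$ spaces, as in \cite{GMM}, but with a weight of order $7/4$, below the energy. The estimate is closed by a double Duhamel iteration and the entropy bound, in the spirit of \cite{Guo,DHWY}, and it relies on Carleman's bound for plane integrals of $Q^+$ \cite{Car}. Cold axial jets on nested annuli, with a splitting into cold and hot particles, are used in \cite{OAI} to prove nonuniqueness through a chain reaction. Here the chain reaction is kept subcritical and the jets act as screens. A physical analogue is the screening of an ablating pellet by its own vapour \cite{PT}.

\paragraph{Plan of the paper.} Section \ref{SecSetting} contains the collision geometry, the local theory and the definition of the data. Section \ref{SecTransport} gathers estimates on damped transport, which are used in Section \ref{SecGlobal} to obtain global bounds. The shielding inequality is established in Section \ref{SecShield}, and both theorems are deduced in Section \ref{SecProof}.

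\section{Setting and first properties}\label{SecSetting}

\subsection{Notations and collision geometry}

We write $x=(y,x_3)$ and $v=(\bar v,v_3)$, with $y\in\TT^2$ and $\bar v\in\RR^2$. We set $\theta_v=\bar v/|\bar v|$ and $\cD=\partial_t+v\cdot\nabla_x$, and $|y|$ is the distance from $y$ to $0$ in $\TT^2$. For a function $\varphi$ on $[0,T]\times\TT^3\times\RR^3$, possibly depending on $v$ only, let
\[
\varphi^*(v)=\sup_{t,x}|\varphi(t,x,v)|,\qquad\|\varphi\|_\sigma=\int\jp v^\sigma\varphi^*\,dv,\qquad[\varphi,\psi]_\sigma=\|\varphi\|_\sigma\|\psi\|_0+\|\varphi\|_0\|\psi\|_\sigma .
\]
We fix $\kappa=7/4$. Unless otherwise stated, $C$ and $c$ are absolute positive constants.

The operator $Q^+$ is symmetric, and
\[
Q^+(F,G)=\iint F(p)G(p_*)\,q_{p,p_*}\,dp\,dp_*,\qquad q_{p,p_*}(v)=\frac1\pi\,\delta_0\big((v-p)\cdot(v-p_*)\big).
\]
The measure $q_{p,p_*}$ is $|p-p_*|$ times the uniform probability on the sphere with diameter $[p,p_*]$. On this sphere $\jp v\leq\jp p\jp{p_*}$, and $\jp v^\sigma\leq\jp p^\sigma+\jp{p_*}^\sigma$ for $0\leq\sigma\leq2$.

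\begin{lemma}\label{LemSphere}
Let $p\neq p_*$, $q=q_{p,p_*}$, $a\in\RR^2$ and $\theta\in\Sp^1$.
\begin{enumerate}[(i)]
\item The marginal of $q$ in any direction of $\RR^3$ has a density bounded by $1$. Its marginal in $\bar v$ has a density $P$, supported in a disk of diameter $|p-p_*|$, with $\|P\|_{L^{3/2}}=C|p-p_*|^{1/3}$ and
\begin{equation}\label{Lines}
\int_0^\infty P(a+r\theta)\,dr\leq1,\qquad\int_0^\infty rP(r\theta)\,dr\leq\frac{|p-p_*|}{2\pi}+\frac{|\bar p+\bar p_*|}2 .
\end{equation}
\item For $\psi\geq0$ on $\Sp^1$, $\int\psi(\theta_v)|\bar v|^{-1}q(dv)\leq\int_{\Sp^1}\psi$. The image of $\one_{r>0}\,dr\,q(dv)$ under $(r,v)\mapsto Y=r(\bar v-a)$ has a density bounded by $1/|Y|$.
\item For any Borel set $B$, $\int_B|\bar v|^{-1}q(dv)\leq C\big(q(B)/q(\RR^3)\big)^{1/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a uniform point on a sphere, the height and the azimuth along any axis are independent and uniform. This gives the first claim. With $\varrho=|p-p_*|/2$ and $o=(\bar p+\bar p_*)/2$, it also gives $P(\bar v)=\pi^{-1}(\varrho^2-|\bar v-o|^2)^{-1/2}$ on $\{|\bar v-o|<\varrho\}$. On a line which meets this disk, $P$ has the form $\pi^{-1}(l^2-(r-r_0)^2)^{-1/2}$ with $l\leq\varrho$. Its integral is $1$, and the integral of $(r-r_0)_+P$ is $l/\pi$. Since $|r_0|\leq|o|$ when $a=0$, we obtain \eqref{Lines}. Point (ii) follows by using polar coordinates centred at $0$ and at $a$.

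For (iii) it suffices to show that $\{|\bar v|\leq\eta\varrho\}$ has probability at most $C\eta^{3/2}$ for small $\eta$. If $|o|\leq\varrho/2$, this probability is $O(\eta^2)$. Otherwise the azimuth is confined to an interval of length $C\eta$. So is the square of the normalized height, which is thus confined to a set of measure $C\eta^{1/2}$.
\end{proof}

\subsection{Strong and renormalized solutions}

\begin{prop}\label{PropLocal}
Let $0\leq f_0-M\in C_c^\infty$. There is a unique maximal strong solution $f$. If its lifespan is finite, the norm $\|f\|_1$, taken on $[0,T]$, is unbounded as $T$ approaches the lifespan. The solution is bounded on compact time intervals, conserves mass, momentum and energy, and satisfies the $H$-theorem.
\end{prop}

\begin{proof}
\textbf{Step 1.} Under $q_{p,p_*}$, the variable $|v|^2$ is uniform on an interval contained in $[0,|p|^2+|p_*|^2]$ and having the same midpoint. By convexity, for any integer $n\geq3$, the mean of $|v|^{n-1}$ is at most $\frac2{n+1}(|p|+|p_*|)^{n-1}$. Since $\jp v^{n-1}\leq2|v|^{n-1}+C_n$, we get the Povzner inequality
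\begin{equation}\label{Povzner}
\|Q^+(F,G)\|_{n-1}\leq\frac4n[F,G]_n+C_n\big(\|F\|_{n-1}\|G\|_1+\|F\|_1\|G\|_{n-1}\big).
\end{equation}

\textbf{Step 2.} Consider more generally $f_0\geq0$, continuous in $x$, with all $\|f_0\|_n$ finite and $f_0\geq\alpha>0$ for $|v|\leq1$. Let $\Psi(f)$ be the solution $g$ of $(\cD+L[f])g=Q^+(f,f)$ with $g(0)=f_0$. Suppose that $f\geq0$, that $f\geq\alpha/2$ for $|v|\leq1$, and that $\|f\|_1\leq A$. Then $L[f]\geq c\alpha\jp v$, so that
\[
\Psi(f)^*\leq f_0^*+\min\big(T,(c\alpha\jp v)^{-1}\big)\,Q^+(f^*,f^*).
\]
By \eqref{Povzner} and interpolation, for all $n\geq n_0(\alpha,A)$,
\begin{equation}\label{Moments}
\|\Psi(f)\|_n\leq\|f_0\|_n+\tfrac12\|f\|_n+C_{n,\alpha,A}.
\end{equation}
Take $A=2\|f_0\|_1$ and $n=n_0$, and add the constraint $\|f\|_n\leq2\|f_0\|_n+2C_{n,\alpha,A}$. The resulting set of functions continuous in $(t,x)$ is stable under $\Psi$ for small $T$. For $f,\tilde f$ in this set, $g=\Psi(f)-\Psi(\tilde f)$ solves
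\[
(\cD+L[f])g=Q^+(f-\tilde f,f+\tilde f)-\Psi(\tilde f)L[f-\tilde f].
\]
In the same way, with $C'$ independent of $T$,
\[
\|g\|_n\leq\tfrac12\|f-\tilde f\|_n+C'\|f-\tilde f\|_1,\qquad\|g\|_1\leq C'T\|f-\tilde f\|_n .
\]
For small $T$, the map $\Psi$ is therefore a contraction for $\|\cdot\|_n+4C'\|\cdot\|_1$. Applying \eqref{Moments} to the iterates bounds all the higher moments. This gives local existence and uniqueness.

\textbf{Step 3.} If $\|f\|_1\leq A$ on $[0,T)$, then $f\geq Me^{-AT\jp v}$ there. Hence \eqref{Moments} bounds all the norms $\|f\|_n$, and $f$ can be continued beyond $T$.

To see that $f$ is bounded we follow \cite{Car}. We have $f^*\leq F:=f_0^*+TQ^+(f^*,f^*)$, and the integrals of $F$ over planes are bounded, by Lemma \ref{LemSphere}(i). Now
\[
Q^+(F,F)(v)=\frac1\pi\int\frac{F(p)}{|v-p|}\Big(\int_{v+(v-p)^\perp}F\Big)dp,
\]
and $\int F(p)|v-p|^{-1}dp$ is twice the mean of the integrals of $F$ over the planes through $v$. Thus $Q^+(F,F)$ is bounded, and so is $f$. Finally $|\ln f|\leq C_T\jp v^2$, which justifies the usual proofs of the conservation laws and of the $H$-theorem.
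\end{proof}

We use the following classical results in the periodic setting. Weak stability and the lower semicontinuity of the entropy dissipation are due to \cite{DL89,DL91}, the identification of the limit in (ii) to \cite{Des}, and the strong convergence in both statements to \cite{Lio}.

\begin{thm}[DiPerna--Lions, Desvillettes, Lions]\label{ThmLions}
Consider global renormalized solutions of \eqref{Boltz} whose mass, energy, entropy and total entropy dissipation are bounded by a common constant.
\begin{enumerate}[(i)]
\item If $f^n$ are such solutions and $f^n(0)$ converges in $L^1$, then a subsequence converges in $C([0,T];L^1)$, for all $T$, to such a solution. The entropy and its dissipation are lower semicontinuous along this subsequence.
\item If $f$ is such a solution and $s_n\to\infty$, then a subsequence of $f(s_n+\cdot)$ converges in $C([0,1];L^1)$ to a Maxwellian independent of $(t,x)$.
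\end{enumerate}
\end{thm}

\subsection{The initial data}

Let $\delta=10^{-7}$. Fix a smooth probability density $\rho\leq2/\delta$ supported in $[1,1+\delta]$, and a smooth radial probability density $\chi\leq1$ supported in the unit ball of $\RR^3$. The constants $\tau\in(0,\delta/2)$, $\eps_*\in(0,1)$ and $V_*>1$ will be chosen later.

\begin{defi}
A finite or infinite family $(\eps_k,V_k)_{k\geq1}$ of positive numbers is \emph{admissible} if
\[
\sum_k\eps_k\leq\eps_*,\qquad V_1\geq V_*,\qquad V_k\geq e^{1/\eps_k},\qquad V_{k+1}\geq e^{V_k}.
\]
With $R_k=\eps_kV_k^{-2}$ and $\vt_k=V_k^{-20}$, the associated datum is
\[
f_0=M(v)+\sum_k\rho_k(|y|)\chi_k(v),\qquad\rho_k(r)=\frac\tau{R_k}\rho\Big(\frac r{R_k}\Big),\qquad\chi_k(v)=\frac1{\vt_k^3}\chi\Big(\frac{v-V_ke_3}{\vt_k}\Big).
\]
\end{defi}

For $V_*$ large, the numbers $2^k$, $1/\eps_k$ and $V_{k-1}$ are at most $\ln V_k$. We use this without further comment. We have $\int\rho_k\,dr=\tau$ and $\rho_k\leq1/R_k\leq V_k^3$, and the mass $\mu_k$ of the $k$-th shield is at most $2\pi(1+\delta)\tau R_k$. The shields have disjoint supports and $\rho_k\chi_k\leq V_k^{63}$. Since $(M+b)\ln(1+b/M)-b\leq b\ln(1+b/M)$ for $b\geq0$, we obtain $f_0\in L^{65/64}$ and
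\begin{equation}\label{DataSmall}
\cH(f_0)+\iint\jp v^2(f_0-M)\,dv\,dx\leq C\sum_k\eps_k .
\end{equation}

Until Section \ref{SecProof}, the family is finite, of length $N$, and $f$ is the strong solution. By uniqueness, $f$ does not depend on $x_3$, and it is invariant under the simultaneous rotation of $y$ and $\bar v$ by $\pi/2$. We have $|f-M|=2(M-f)_++f-M$ and $\iint(M-f)_+^2/M\leq2\cH(f)$. The conservation laws, the $H$-theorem and the Cauchy--Schwarz inequality therefore give
\begin{equation}\label{L1Small}
\iint\jp v^2|f(t)-M|\,dv\,dy\leq C\sqrt{\eps_*}.
\end{equation}

\section{Damped transport estimates}\label{SecTransport}

Let $\cV=\{|v|\leq1,\ |\bar v|\geq1/2\}$ and $\mu_0=\int_\cV M$. Suppose that $h\geq0$ satisfies
\begin{equation}\label{Lower}
\int_\cV(M-h)_+(t,y,v)\,dv\leq\frac{\mu_0}2\qquad\text{for all $t\leq T$ and }|y|\geq\frac18 .
\end{equation}
Then $L[h]\geq c\jp v$ for $|y|\geq1/8$. A segment of length $r$ in $\TT^2$ has a part of length at least $(3r-1)/4$ in this region. Hence there are absolute constants $C_0\geq2$ and $c_0>0$ such that
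\begin{equation}\label{Damping}
\exp\Big(-\int_0^sL[h](t-s',y-s'\bar v,v)\,ds'\Big)\leq\gamma(s|\bar v|),\qquad\gamma(r):=\min(1,C_0e^{-c_0r}).
\end{equation}
Any Duhamel operator whose damping is at least $L[h]$ is thus dominated by
\[
\cT S(t,y,v)=\int_0^t\gamma(s|\bar v|)\,S(t-s,y-s\bar v,v)\,ds .
\]
Particles coming from a small disk are located by means of the weight
\[
\Theta_R(y,v)=\Theta_R(y,\theta_v)=\exp\big(-c_0\inf\{r\geq0:\ |y-r\theta_v|\leq R\}\big).
\]

\begin{lemma}\label{LemRays}
Let $R\leq1/8$ and $\sigma\in[0,2]$, and let $F,G\geq0$ be functions of $v$. Then
\begin{enumerate}[(i)]
\item $\int_{\Sp^1}\Theta_R\,d\theta\leq CR/(R+|y|)$ and $\int_{\TT^2}\Theta_R\,dy\leq CR$;
\item $\cT(F\one_{|y|\leq R})\leq CR\,|\bar v|^{-1}F\,\Theta_R$;
\item $\|\cT Q^+(F,G)\|_\sigma\leq C[F,G]_\sigma$;
\item $\|\cT Q^+(F\Theta_R,G)\|_\sigma\leq CR|\ln R|\,[F,G]_\sigma$ and $\|\cT(ML[F\Theta_R])\|_\sigma\leq CR|\ln R|\,\|F\|_1$.
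\end{enumerate}
\end{lemma}

\begin{proof}
Lifting $y$ to $\RR^2$, we have
\begin{equation}\label{Images}
\Theta_R(y,\theta)\leq C\sum_{n\in\mathbb{Z}^2}e^{-c_0|y-n|}\,\one_{\{\mathrm{dist}(y-n,\RR\theta)\leq R\}},
\end{equation}
which gives (i). A ray crosses the disk along chords of length at most $2R$, separated by gaps of length at least $1/2$. This gives (ii). Point (iii) follows from $(\cT S)^*\leq CS^*/|\bar v|$ and Lemma \ref{LemSphere}(ii).

Let $\alpha$ be the angle between $\theta_v$ and $\theta_p$. Using \eqref{Images} and $r+|y-r\theta_v-n|\geq|y-n|$, we find
\[
\int_0^\infty\gamma(r)\,\Theta_R(y-r\theta_v,\theta_p)\,dr\leq C\min\Big(1,\frac R{|\sin\alpha|}\Big).
\]
The integral of the right-hand side in $\theta_v$ is at most $CR|\ln R|$. Lemma \ref{LemSphere}(ii), applied for fixed $p$ and $p_*$, gives the first part of (iv). The second part is obtained in the same way, since $M(v)|v-p|\leq C\jp p\,Q^+(M,M)(v)$.
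\end{proof}

The linearized collision terms are dominated by a multiple of
\[
\cK\varphi=Q^+(M,\varphi)+Q^+(M,M)\int\jp w\varphi\,dw,
\]
and $\|\cT\cK\varphi\|_\kappa\leq C\|\varphi\|_\kappa$ by Lemma \ref{LemRays}(iii). With so low a weight, large velocities provide no small factor. We therefore need a smoothing estimate which is uniform in the speed. Let
\[
\cE(\varphi)=\sum_{j\geq0}2^{j\kappa}\sup_{t\leq T}\int_{\TT^2}\int_{2^j\leq\jp v<2^{j+1}}|\varphi|\,dv\,dy .
\]

\begin{lemma}\label{LemSmoothing}
For all $\epsilon>0$ there is $C_\epsilon$, independent of $T$, such that for all $\varphi\geq0$,
\[
\|(\cT\cK)^2\varphi\|_\kappa\leq\epsilon\|\varphi\|_\kappa+C_\epsilon\,\cE(\varphi).
\]
\end{lemma}

\begin{proof}
We have $\cK\varphi=Q^+(M,\tilde\varphi)$ with $\tilde\varphi=\varphi+M\int\jp w\varphi\,dw$, and the map $\varphi\mapsto\tilde\varphi$ is bounded for $\|\cdot\|_\kappa$ and for $\cE$. It is thus enough to estimate $\cT\cK\cT Q^+(M,\varphi)=I_1+I_2$. Here
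\begin{multline*}
I_1(t,y,v)=\int\gamma(s|\bar v|)\,\gamma(r|\bar w|)\,\varphi(t-s-r,y-s\bar v-r\bar w,p)\\
\times M(w_*)q_{w,w_*}(v)\,M(p_*)q_{p,p_*}(dw)\,dw_*\,dp_*\,dp\,dr\,ds,
\end{multline*}
with $\varphi=0$ at negative times. The term $I_2$ is obtained by replacing $M(w_*)q_{w,w_*}(v)\,dw_*$ with $Q^+(M,M)(v)\jp w$.

\medskip
\textbf{Step 1.} We remove degenerate configurations. Let $\eta\in(0,1)$ and $W=\jp p$. Let $n=(w-v)/|w-v|$, and let $n'$ be the unit normal at $w$ to the sphere with diameter $[p,p_*]$. In both integrals we call a configuration good if
\[
|p_*|\leq\eta^{-1},\quad|p-p_*|\geq\eta W,\quad|\bar w|\geq\eta|p-p_*|,\quad r|\bar w|\leq\eta^{-1},\quad s|\bar v|\leq\eta^{-1},
\]
and if, in addition, $\eta\leq|\bar v|\leq|v|\leq\eta^{-1}$ in the case of $I_2$, and
\[
|w_*|\leq\eta^{-1},\quad|w-w_*|\geq\eta\jp w,\quad\min(|\bar v|,|v_3-w_{*3}|)\geq\eta|w-w_*|,\quad|n\cdot n'|\geq\eta
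\]
in the case of $I_1$.

For the other configurations, we bound $\varphi$ by $\varphi^*(p)$ and integrate against $\jp v^\kappa dv$. In $I_1$ we use $\jp v\leq\jp p\jp{p_*}\jp{w_*}$. For fixed $p$, we then integrate successively against
\[
\jp{p_*}^\kappa M\,dp_*,\quad\frac{q_{p,p_*}(dw)}{|\bar w|},\quad|\bar w|\gamma(r|\bar w|)\,dr,\quad\jp{w_*}^\kappa M\,dw_*,\quad\frac{q_{w,w_*}(dv)}{|\bar v|},\quad|\bar v|\gamma(s|\bar v|)\,ds .
\]
These kernels have bounded masses. Each condition above fails on a set whose mass, for the corresponding kernel, tends to $0$ with $\eta$, uniformly in the preceding variables. For the two spherical kernels this follows from Lemma \ref{LemSphere}(i) and (iii), and from the fact that, given $w$ and $w_*$, the law of $n$ has a density at most $1/\pi$ on $\Sp^2$. The term $I_2$ is treated likewise, using $\jp w\leq\jp p\jp{p_*}$. We fix $\eta$ so that these configurations contribute at most $\frac\epsilon2\|\varphi\|_\kappa$.

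\medskip
\textbf{Step 2.} We treat the good part of $I_1$. Set $s'=r+s$ and $Y=r(\bar w-\bar v)$, so that $\varphi$ is evaluated at $(t-s',y-s'\bar v-Y,p)$. We have $|v|\leq C_\eta W$, $s'\leq C_\eta/W$, $|Y|\leq C_\eta$ and $|v_3-w_{*3}|\geq\eta^4W$.

Fix $v,p,p_*,w_*,s'$ and write $w=v+\lambda n$. The Dirac mass in $q_{w,w_*}(v)$ confines $n$ to the unit circle of $(v-w_*)^\perp$, and turns $dw$ into $\lambda\,d\lambda\,dn/|v-w_*|$. The function $\lambda\mapsto(w-p)\cdot(w-p_*)$ has at most two zeros. At each of them its derivative has modulus $|p-p_*||n\cdot n'|\geq\eta^2W$. For each zero, put $Z=r\lambda n\in(v-w_*)^\perp$, so that $Y=\bar Z$. Then
\[
\frac{\lambda\,dr\,dn}{|v-w_*|}=\frac{dZ}{|Z|\,|v-w_*|}\leq\frac{dY}{|Y|\,|v_3-w_{*3}|}.
\]
Therefore the good part of $I_1$ is at most
\[
C_\eta\int W^{-2}\,\one_{|v|\leq C_\eta W}\int_0^{C_\eta/W}\!\!\int_{|Y|\leq C_\eta}\varphi(t-s',y-s'\bar v-Y,p)\,\frac{dY}{|Y|}\,ds'\,dp .
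\]
By Lemma \ref{LemSphere}(ii) with $a=\bar v$, the good part of $I_2$ is at most
\[
C_\eta\,\one_{|v|\leq1/\eta}\int W\int_0^{C_\eta}\!\!\int_{|Y|\leq C_\eta}\varphi(t-s',y-s'\bar v-Y,p)\,\frac{dY}{|Y|}\,ds'\,dp .
\]

\medskip
\textbf{Step 3.} For any $\eta'\in(0,1)$, the integral in $Y$ is at most $C_\eta\big(\eta'\varphi^*(p)+\|\varphi(t-s',\cdot,p)\|_{L^1}/\eta'\big)$. We split the integral in $p$ into dyadic shells, take the supremum in $(t,y)$ on each shell, and integrate against $\jp v^\kappa dv$. The good parts then contribute at most $C_\eta\big(\eta'\|\varphi\|_\kappa+\cE(\varphi)/\eta'\big)$. We conclude by choosing $\eta'$ small.
\end{proof}

\section{Global bounds}\label{SecGlobal}

We first decompose $f$. A \emph{label} of the $k$-th shield is a pair $(\xi,a)$ with $R_k\leq|\xi|\leq(1+\delta)R_k$ and $|a-V_ke_3|\leq\vt_k$. The density $\beta_k$ of the particles of this shield which have not collided is given by
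\[
\beta_k(t,\xi+t\bar a,a)=\rho_k(|\xi|)\chi_k(a)\,e^{-\Lambda(t,\xi,a)},\qquad\Lambda(t,\xi,a)=\int_0^tL[f](s,\xi+s\bar a,a)\,ds .
\]
Let $T_0$ be a large constant and $t_k=kT_0$. We set $b_k=\zeta_k\beta_k$, where $\zeta_k(t)=\min(1,(t_k+1-t)_+)$. The support of $b_k$ stays within a distance $(t_k+1)\vt_k\ll\delta R_k$ of the initial annulus, so the $b_k$ have disjoint supports in $y$. Along each label,
\begin{equation}\label{Budget}
\int_0^\infty(b_kL[f])(t,\xi+t\bar a,a)\,dt\leq\rho_k(|\xi|)\chi_k(a).
\end{equation}
The rest of the gas, $h=f-\sum_kb_k$, satisfies $h(0)=M$ and
\[
(\cD+L[f])h=Q^+(h,h)+\sum_k(S_k+J_k),\qquad S_k=2Q^+(b_k,h),\quad J_k=Q^+(b_k,b_k)+|\zeta_k'|\beta_k .
\]
Since $f\geq\sum_k\beta_k$, we have $h\geq0$.

Let $\cT_fS$ be the solution of $(\cD+L[f])g=S$ with $g(0)=0$. We define the \emph{shadow} $z$, the \emph{debris} $d_N,\dots,d_1$ in this order, and the remainder $u$ by
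\[
z=\cT_f\Big(M\sum_kL[b_k]\Big),\qquad d_k=2\,\cT_fQ^+\Big(b_k,\,h-\sum_{j>k}d_j\Big),\qquad h=M+u-z+\sum_kd_k .
\]
We have $0\leq z\leq M$. Since $h\geq\sum_k\cT_fS_k$, a descending induction gives $0\leq d_k\leq\cT_fS_k$. As $Q^+(M,M)=ML[M]$, we find, with $g=h-M=u-z+\sum_kd_k$,
\begin{equation}\label{EqU}
u=\cT_f\Big(2Q^+(M,g)-ML[g]+Q^+(g,g)+\sum_kJ_k+2\sum_{k<j}Q^+(b_k,d_j)\Big).
\end{equation}
Finally we introduce the functions of $v$
\[
H_k=M+u^*+\sum_{j\leq k}d_j^*,\qquad G_k=M+H_k+\sum_{j<k}V_j^3\chi_j .
\]

\begin{prop}\label{PropGlobal}
There are absolute constants $T_0,\tau_*,\eps_*,V_*$ such that, for $\tau\leq\tau_*$ and any finite admissible family, $f$ is global and $h$ satisfies \eqref{Lower}. Moreover, on any time interval, for $0\leq\sigma\leq\kappa$ and $1\leq k\leq N$:
\begin{enumerate}[(a)]
\item $\|u\|_\kappa\leq1$, $\|H_k\|_\sigma\leq C2^kV_k^\sigma$, and $\int\jp v^\sigma d_k\,dv\leq C2^kV_k^\sigma R_k/(R_k+|y|)$;
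\item $\|\cT Q^+(d_k,G_k)\|_\kappa\leq V_k^{-1/5}$;
\item $\Lambda(t_k,\xi,a)\geq cV_k$ for every label of the $k$-th shield, and $\|J_k\|_\kappa\leq V_k^{-10}$;
\item $\int_\cV h\,dv\geq\mu_0/2$ for $t\geq t_k$ and $|y|\geq R_k^{1/2}$.
\end{enumerate}
\end{prop}

Since $h\leq M+|u|+\sum_jd_j$, point (a) implies
\begin{equation}\label{MomentsH}
\int\jp v^\sigma h\,dv\leq C2^kV_k^\sigma\quad\text{for }|y|\geq\frac{R_k}2,\qquad\int_{\TT^2}\Big(\int\jp v^\kappa h\,dv\Big)^2dy\leq C .
\end{equation}

\begin{proof}
Let $\eta_0\leq\mu_0/32$ be a small constant. We assume that \eqref{Lower} and $\|u\|_\kappa\leq2\eta_0$ hold on $[0,T]$. We prove (a)--(d) on this interval, and we improve both assumptions by a factor $2$. The quantities involved are continuous in $T$ and vanish at $T=0$, so the bounds then hold on the whole lifespan. They bound $\|f\|_1$, and $f$ is global by Proposition \ref{PropLocal}.

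\medskip
\textbf{Step 1.} We estimate the debris. Write $\Theta_k=\Theta_{2R_k}$. We have $b_k\leq\frac{2\tau}{\delta R_k}\chi_k\one_{|y|\leq2R_k}$ and $h-\sum_{j>k}d_j\leq H_k$. By \eqref{Damping} and Lemma \ref{LemRays}(ii),
\[
d_k\leq E_k\Theta_k,\qquad E_k=\frac{C\tau}{\delta}\,\frac{Q^+(\chi_k,H_k)}{|\bar v|}.
\]
By Lemma \ref{LemSphere}(ii), $\|E_k\|_\sigma\leq\frac14(\|H_k\|_\sigma+V_k^\sigma\|H_k\|_0)$ if $\tau_*$ is small. Also $H_k\leq H_{k-1}+E_k$, and all these norms are finite. An induction on $k$ gives first $\|H_k\|_0\leq2^k\|H_0\|_0$, and then $\|H_k\|_\sigma\leq2^kV_k^\sigma\|H_0\|_\kappa$. The last bound in (a) follows from Lemmas \ref{LemSphere}(ii) and \ref{LemRays}(i). By Lemma \ref{LemRays}(iv), for $V_*$ large,
\begin{equation}\label{DebrisSmall}
\|\cT Q^+(d_k,G_k)\|_\kappa+\|\cT(ML[d_k])\|_\kappa\leq CR_kV_k^\kappa(\ln V_k)^C\leq V_k^{-1/5}.
\end{equation}
This proves (b).

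\medskip
\textbf{Step 2.} We estimate the shadow. Let $\ell$ be the transverse distance travelled by the backward characteristic from $(t,y,v)$ before it meets the spatial support of one of the $b_j$. The Duhamel formula for $z$ and \eqref{Damping} give
\begin{equation}\label{Shadow}
z(t,y,v)\leq M(v)\gamma(\ell),\qquad\text{and in particular}\qquad z\leq C_0M\Theta_1 .
\end{equation}
The functions $b_j$ with $j<k$ vanish after time $t_{k-1}+1$. Hence $z\leq CM(\Theta_k+e^{-c_0T_0/4})$ for $v\in\cV$ and $t\geq t_k$. Since $h\geq M-u^*-z$, point (d) follows from Lemma \ref{LemRays}(i) when $T_0$ and $V_*$ are large.

\medskip
\textbf{Step 3.} We show that the $k$-th shield is used up before time $t_k$. We drop the index $k$ from $R$, $V$ and $\vt$. Let $\lambda^-(t,r)$ be the infimum of $\Lambda(t,\xi,a)$ over the labels with $|\xi|=r$, and let
\[
m^+(t,r)=\int_r^\infty\rho_k(r')\,e^{-\lambda^-(t,r')}dr' .
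\]
Set $t'=t_{k-1}+T_0/2$ and $s_0=6R$. Fix $t\in[t',t_k]$ and a label $(\xi,a)$, and put $y=\xi+t\bar a$. Let $\mathcal{C}$ be the set of $v\in\cV$ such that $-\theta_v\cdot\xi\geq|\xi|/\sqrt2$. Then $\int_{\mathcal{C}}M=\mu_0/4$.

For $v\in\mathcal{C}$, the point $y-s_0\bar v$ is outside the disk of radius $2R$, and the backward ray moves away from it. The ray can only return to this disk around the torus, which corresponds to the terms $n\neq0$ in \eqref{Images}. It cannot meet the shields $j<k$ within a distance $T_0/4-1$. Hence \eqref{Shadow} gives
\[
\int_{\mathcal{C}}h(t-s_0,y-s_0\bar v,v)\,dv\geq\frac{\mu_0}4-2\eta_0-CR-Ce^{-c_0T_0/4}\geq\frac{\mu_0}8 .
\]
On the remaining piece of characteristic we have $f=h+b_k$, and the integral of $L[h]$ is at most $1$ by \eqref{MomentsH}. A particle of the shield with velocity $a'$, met at time $t-s$, has initial position
\begin{equation}\label{Path}
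\xi(s)=y-t\bar a'-s(\bar v-\bar a').
\end{equation}
Here $|\xi(0)-\xi|\leq2t\vt$ and $\frac d{ds}|\xi(s)|\geq1/4$. As $\Lambda$ is non-decreasing in time, the integral of $L[b_k]$ is at most $8Vm^+(t-s_0,|\xi|)+1$. Since $(\cD+L[f])h\geq0$, we obtain
\begin{equation}\label{Rate}
\partial_t\Lambda(t,\xi,a)\geq\frac V2\int_{\mathcal{C}}h(t,y,v)\,dv\geq c_1Ve^{-8Vm^+(t-s_0,|\xi|)},
\end{equation}
where $c_1\in(0,1)$ does not depend on $T_0$.

Let $\nu(t,r)=\int_{t'}^tc_1Ve^{-8Vm^+(s,r)}ds$. Since $Vs_0\leq1$, we have $\lambda^-\geq\nu-1$. Thus $\tilde m(t,r):=\int_r^\infty\rho_ke^{1-\nu}dr'\geq m^+(t,r)$, and
\[
\partial_t\tilde m(t,0)\leq-\int_0^\infty\rho_ke^{1-\nu}\,c_1Ve^{-8V\tilde m(t,r)}dr=-\frac{c_1}8\big(1-e^{-8V\tilde m(t,0)}\big).
\]
As $\tilde m(t',0)\leq1$, we have $m^+\leq1/V$ from time $t'+C$ on. By \eqref{Rate}, $\Lambda$ then grows at rate $cV$. This gives the first part of (c) when $T_0$ is large. The second part follows, since $\|J_k\|_\kappa\leq CV^\kappa(V^6\vt+V^3e^{-cV})$.

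\medskip
\textbf{Step 4.} We close the argument. In \eqref{EqU}, we use \eqref{DebrisSmall} for the terms which contain debris, attaching each product to the largest index in it. For the other terms which contain $z$, we use \eqref{Shadow} and Lemma \ref{LemRays}(iv). We also have $\|\cT J_k\|_\kappa\leq(t_k+1)V_k^{-10}$. Therefore
\[
|u|\leq C\,\cT\cK|u|+\cR,\qquad\|\cR\|_\kappa\leq C\|u\|_\kappa^2+CV_1^{-1/5}.
\]
We iterate once and apply Lemma \ref{LemSmoothing}:
\[
\|u\|_\kappa\leq\tfrac14\|u\|_\kappa+C\cE(u)+C\|u\|_\kappa^2+CV_1^{-1/5}.
\]
Now $u=(f-M)+z-\sum_k(b_k+d_k)$. Since $\kappa<2$, \eqref{L1Small} gives $\cE(f-M)\leq C\sqrt{\eps_*}$. By Lemma \ref{LemRays}(i), the other terms contribute at most $C\sum_k2^kR_kV_k^\kappa\leq CV_1^{-1/5}$ to $\cE(u)$. We choose $\eta_0$ so as to absorb the quadratic term, and then $\eps_*$ and $V_*$ so that $\|u\|_\kappa\leq\eta_0$. Finally, for $|y|\geq1/8$, $\int_\cV(M-h)_+\,dv\leq\eta_0+CR_1\leq\mu_0/4$.
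\end{proof}

\section{The shielding inequality}\label{SecShield}

We now isolate the gas which reaches the axis through the first $k$ shields. For $0\leq k\leq N$, let $f^{(k)}=f-\sum_{j>k}b_j$, and let $g_k$ solve the linear problem
\[
(\cD+L[f^{(k)}])g_k=Q^+(f^{(k)},f^{(k)}),\qquad g_k(0)=f^{(k)}(0).
\]
The corresponding fluence on the axis is
\[
\Phi_k(t)=\int_0^t\!\!\int|\bar v|\,g_k(s,0,v)\,dv\,ds .
\]
Let $F_k=f^{(k)}-\sum_{j>k}d_j\geq0$. We have
\begin{equation}\label{InnerDebris}
0\leq Q^+(f^{(k)},f^{(k)})-Q^+(F_k,F_k)\leq2\sum_{j>k}Q^+(d_j,G_j).
\end{equation}
By Proposition \ref{PropGlobal} and Lemma \ref{LemRays}(iii), $\|F_k\|_\kappa+\|g_k\|_\kappa\leq B_k$, where $B_k$ depends only on $V_1,\dots,V_k$. In particular $\Phi_0(t)\leq B_0t$, with $B_0$ absolute.

We first show that, at the scale of the next shield, $g_k$ hardly depends on the position.

\begin{lemma}\label{LemContinuity}
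Fix $k\geq0$, $(\eps_j,V_j)_{j\leq k}$ and $T>0$. As $V_{k+1}\to\infty$, uniformly over the finite admissible families which extend these values,
\[
\sup_{t\leq T,\ |y|\leq2R_{k+1}}\int\jp v^{3/2}\,|g_k(t,y,v)-g_k(t,0,v)|\,dv\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Since $\|g_k\|_\kappa\leq B_k$ and $\kappa>3/2$, we may omit the weight. Consider a sequence of families with $V_{k+1}\to\infty$, and a sequence of points $y_0\to0$. It suffices to prove the convergence along a subsequence. Write $\Delta\varphi=\varphi(\cdot,\cdot+y_0,\cdot)-\varphi$ and $F=F_k$.

\medskip
\textbf{Step 1.} The initial data converge in $L^1$. By Theorem \ref{ThmLions}(i), we may assume that the solutions converge in $C([0,T];L^1)$. Since $f-F\to0$ in this space, $\sup_t\|\Delta F(t)\|_{L^1}\to0$. By H\"older's inequality,
\begin{equation}\label{L3}
\sup_t\int\jp p\,\|\Delta F(t,\cdot,p)\|_{L^3(\TT^2)}\,dp\leq\big(2\|F\|_{3/2}\big)^{2/3}\sup_t\|\Delta F(t)\|_{L^1}^{1/3}\longrightarrow0 .
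\end{equation}
By Proposition \ref{PropGlobal}(a), the $L^3(\TT^2)$ norm of $\int\jp p\,d_j\,dp$ is at most $C2^jV_jR_j^{2/3}\leq C2^jV_j^{-1/3}$. Hence $\psi:=\int\jp p|\Delta f^{(k)}|\,dp$ satisfies $\sup_t\|\psi(t)\|_{L^3}\to0$.

\medskip
\textbf{Step 2.} Let $G=g_k(0)^*+TQ^+(F^*,F^*)$. We subtract the Duhamel formulas for $g_k$ at $y_0$ and at $0$:
\begin{multline*}
|\Delta g_k(t,0,v)|\leq\cR(v)+2\int_0^tQ^+(|\Delta F|,F^*)(t-s,-s\bar v,v)\,ds\\
+G(v)\min\Big(1,\jp v\int_0^t\psi(t-s,-s\bar v)\,ds\Big).
\end{multline*}
The term $\cR$ accounts for $\Delta g_k(0)$ and for the difference \eqref{InnerDebris}, and $\|\cR\|_0\to0$. If $P$ is supported in a disk of diameter $\varrho$, then
\begin{equation}\label{Holder}
\int P(\bar v)\,|\varphi(-s\bar v)|\,d\bar v\leq C\|P\|_{L^{3/2}}\big(s^{-2/3}+\varrho^{2/3}\big)\|\varphi\|_{L^3(\TT^2)} .
\end{equation}
We apply this to the marginal of $q_{p,p_*}$ and to $\varphi=\Delta F(t-s,\cdot,p)$. By Lemma \ref{LemSphere}(i) and \eqref{L3}, the second term tends to $0$ in $L^1_v$, uniformly in $t$.

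For the last term, $\|G\|_{3/4}$ is bounded, so the region $|v|>K$ contributes $O(K^{-3/4})$. The marginal of $G$ in $\bar v$ is bounded in $L^{3/2}$, by Lemma \ref{LemSphere}(i). For fixed $K$, the contribution of $|v|\leq K$ thus tends to $0$ by \eqref{Holder}.
\end{proof}

\begin{prop}\label{PropShield}
There is an absolute constant $\tau\in(0,\tau_*]$ with the following property. Given $k\geq1$, $(\eps_j)_{j\leq k}$ and $(V_j)_{j<k}$, there exists $\hat V_k$ such that, for any finite admissible family which extends these values with $V_k\geq\hat V_k$, and for all $t\geq0$,
\begin{equation}\label{Shielding}
\Phi_k(t)\leq\big(\Phi_{k-1}(t)-2.2\,\tau\big)_++2.1\,\tau .
\end{equation}
Moreover, if $\Phi_{k-1}(t)\leq2.2\,\tau$, then $\iint b_k(t)\,dv\,dy\geq\tau R_k/20$.
\end{prop}

\begin{proof}
We drop the index $k$ from $R$, $V$ and $\vt$, and we set $g=g_{k-1}$ and $T=t_k+1$. The symbol $o(1)$ stands for a quantity which tends to $0$ as $V\to\infty$, uniformly in the labels and in the shields $j>k$.

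\medskip
\textbf{Step 1.} We describe the attenuation of $g$ by the $k$-th shield. Let $\tilde g$ solve
\[
(\cD+L[f^{(k)}])\tilde g=Q^+(f^{(k-1)},f^{(k-1)}),\qquad\tilde g(0)=g(0).
\]
Comparing the sources and the damping terms in the equations for $g$, $g_k-b_k$ and $f^{(k-1)}$, we get
\begin{equation}\label{Compare}
\tilde g\leq g,\qquad g_k-b_k\leq\tilde g+\cT(S_k+J_k),\qquad h\leq f^{(k-1)}\leq\tilde g+\sum_{j\geq k}\cT_f(S_j+J_j).
\end{equation}
Let $s_0=5R/|\bar v|$. We claim that, for $t\leq T$ and $|y|\leq2R$,
\begin{equation}\label{Attenuation}
\tilde g\leq g\,e^{-A}\,\one_{\{t\geq s_0,\ |v|\leq V^{3/4}\}}+\cR(t,v),\qquad A=\int_0^{s_0}L[b_k](t-s,y-s\bar v,v)\,ds,
\end{equation}
where $\int_0^T\!\int(V+|v|)\cR\,dv\,dt=o(1)$.

To see this, follow the characteristic backwards for a time $\min(t,s_0)$. It stays in $\{|y|\leq7R\}$, where $f^{(k-1)}=h$ and $g(0)=M$. If $t\geq s_0$, the particles already present at time $t-s_0$ contribute at most $ge^{-A}$. By \eqref{InnerDebris}, we can take
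\[
\cR=g^*\one_{|v|>V^{3/4}}+M\one_{t<s_0}+s_0\,Q^+(H_k,H_k)+2\sum_{j>k}\big(\cT Q^+(d_j,G_j)\big)^*.
\]
The four terms contribute respectively $O(V^{1-3\kappa/4})$, $O(VR)$, $O(VR)$ and $O(VV_{k+1}^{-1/5})$, by Lemma \ref{LemSphere}(ii) and Proposition \ref{PropGlobal}. This proves the claim.

\medskip
\textbf{Step 2.} We show that the debris does little harm to the shield: for every label $(\xi,a)$, with $y(t)=\xi+t\bar a$,
\begin{equation}\label{SelfDamage}
\int_0^TL\Big[\sum_{j\geq k}\cT_f(S_j+J_j)\Big](t,y(t),a)\,dt\leq\frac{C\tau}\delta+o(1).
\end{equation}
The terms $J_j$ contribute $o(1)$ by Proposition \ref{PropGlobal}(c). For $j>k$, we write $\cT_fS_j=d_j+2\sum_{i>j}\cT_fQ^+(b_j,d_i)$. Since $|y(t)|\geq R/2$, these terms contribute $o(1)$ by Proposition \ref{PropGlobal}(a) and (b).

It remains to treat $\cT S_k$. A particle emitted at time $t'$, which hits $y(t)$ at time $t=t'+s$, comes from $y(t')-Y$ with $Y=s(\bar v-\bar a)$. If it was produced by a pair $(p,a')$ with $a'\in\operatorname{supp}\chi_k$, then $|v-a|\leq|p-a'|+2\vt$. Also $\gamma(s|\bar v|)\leq Ce^{-c_0|Y|}$. By Lemma \ref{LemSphere}(ii), the contribution of $\cT S_k$ is at most
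\[
C\int_0^T\!\!\int_{\TT^2}\!\int\frac{b_k(t',y,a')}{|y-y(t')|}\Big(L[h](t',y,a')+2\vt\int h(t',y,p)\,dp\Big)\,da'\,dy\,dt' .
\]
By \eqref{MomentsH} and $b_k\leq V^3\chi_k$, the term containing $\vt$ and the region $|y-y(t')|\leq2T\vt$ contribute $O(V^4\vt)$. Elsewhere we write $y=\xi'+t'\bar a'$, so that $|\xi'-\xi|\leq2|y-y(t')|$. By \eqref{Budget}, we are left with $C\int\rho_k(|\xi'|)|\xi'-\xi|^{-1}d\xi'\leq C\tau/\delta$.

\medskip
\textbf{Step 3.} We bound $A$ from below. Let $\lambda(t,r)$ be the supremum of $\Lambda(t,\xi,a)$ over the labels with $|\xi|=r$, and let
\[
m(t,r)=\int_r^\infty\rho_k(r')\,e^{-\lambda(t,r')}dr' .
\]
The function $m(\cdot,0)$ is continuous and non-increasing, and $m(0,0)=\tau$. Let $\bar t$ be the first time at which it equals $\tau/100$. By Proposition \ref{PropGlobal}(c), $\bar t<t_k$ for large $V$.

Let $s_0\leq t\leq\bar t$ and $|v|\leq V^{3/4}$. Then $|\bar v|\geq5R/T$, so $V^4\vt/|\bar v|=o(1)$. With $V_-=V-2V^{3/4}$ and $\xi(s)$ as in \eqref{Path},
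\[
A\geq V_-\int\chi_k(a')\int_0^{s_0}\rho_k(|\xi(s)|)\,e^{-\lambda(t,|\xi(s)|)}\,ds\,da' .
\]
Let $\mathcal{A}=\{(1-\delta)R\leq|\xi'|\leq(1+2\delta)R\}$. For $|y|\leq2R$, the segment $\xi([0,s_0])$ ends beyond the outer circle of $\mathcal{A}$. If it touches the closed inner disk, it then crosses the whole shield with radial speed at most $2|\bar v|$. In that case the integral in $s$ is at least $\tau/(200|\bar v|)$. In particular,
\begin{equation}\label{Opaque}
A\geq\tau V^{1/4}/400\qquad\text{when }y=0 .
\end{equation}
Now let $y=\xi+t\bar a$ for a label $(\xi,a)$, and put $n=\xi/|\xi|$. Suppose that the segment leaves $\mathcal{A}$ through the outer circle without touching the inner disk. Any segment contained in $\mathcal{A}$ has length at most $5R\sqrt\delta$. Until the exit, the radial speed is therefore at most
\[
\varpi=(-\bar v\cdot n)_++7\sqrt\delta\,|\bar v| .
\]
The integral in $s$ is then at least $m(t,|\xi(0)|)/\varpi\geq(m(t,|\xi|)-2T\vt V^3)/\varpi$. Combining the two cases,
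\begin{equation}\label{Depth}
e^{-A}\leq(1+o(1))\,e^{-V_-m(t,|\xi|)/\varpi}+e^{-\tau V^{1/4}/400}.
\end{equation}

\medskip
\textbf{Step 4.} We estimate the speed of erosion. Along a label, $L[f]=L[h]+L[b_k]$ and $L[b_k]\leq2\vt V^3$. From \eqref{Compare}, \eqref{Attenuation}, \eqref{SelfDamage} and \eqref{Depth}, for $t\leq\bar t$,
\[
\Lambda(t,\xi,a)\leq\frac{C\tau}\delta+o(1)+(1+o(1))V\int_0^t\!\!\int g(s,y(s),v)\,e^{-V_-m(s,|\xi|)/\varpi}\,dv\,ds .
\]
For $m\geq0$ we have $e^{-V_-m/\varpi}\leq C\jp v^{3/2}(1+Vm)^{-3/2}$. By Lemma \ref{LemContinuity}, replacing $y(s)$ with $0$ thus changes the integral in $v$ by at most $o(1)(1+Vm)^{-3/2}$.

The function $g(s,0,\cdot)$ is invariant under the rotation of $\bar v$ by $\pi/2$. For the four rotated vectors, the values of $(-\theta_v\cdot n)_+$, in decreasing order, are at most $(\alpha_1,\alpha_2,\alpha_3,\alpha_4)=(1,1/\sqrt2,0,0)$, whatever $n$ is. We deduce that
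\[
\lambda(t,r)\leq\nu(t,r):=\frac{C\tau}\delta+o(1)+\int_0^t\Gamma(s,m(s,r))\,ds,
\]
where
\[
\Gamma(s,m)=(1+o(1))\frac V4\sum_{i=1}^4\int g(s,0,v)\exp\Big(-\frac{V_-m}{(\alpha_i+7\sqrt\delta)|\bar v|}\Big)dv+\frac{o(1)\,V}{(1+Vm)^{3/2}}.
\]
The terms $o(1)$ are taken here to be non-negative constants. Then $\Gamma$ is non-increasing in $m$. Since $\frac14(1+1/\sqrt2)+7\sqrt\delta<0.43$,
\[
\int_0^\infty\Gamma(s,m)\,dm\leq0.43\,\Phi_{k-1}'(s)+o(1).
\]
Let $\tilde m(t,r)=\int_r^\infty\rho_ke^{-\nu}dr'\leq m(t,r)$. Using $\tilde m(t,r)$ as a new variable of integration,
\[
\partial_t\tilde m(t,0)\geq-\int_0^\infty\rho_ke^{-\nu}\,\Gamma(t,\tilde m(t,r))\,dr\geq-\int_0^\infty\Gamma(t,m)\,dm .
\]
We integrate over $[0,\bar t\,]$. For $\tau$ small and then $V$ large, we obtain $\tau/100\geq0.98\,\tau-0.43\,\Phi_{k-1}(\bar t)$, whence
\begin{equation}\label{Absorbed}
\Phi_{k-1}(\bar t)>2.2\,\tau .
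\end{equation}
If $\Phi_{k-1}(t)\leq2.2\,\tau$, then $t<\bar t$, and the mass of $b_k(t)$ is at least $2\pi R\,m(t,0)\geq\tau R/20$. This is the last claim of the proposition.

\medskip
\textbf{Step 5.} We estimate $\Phi_k$ by means of \eqref{Compare}, noting that $b_k$ vanishes on the axis. By \eqref{Attenuation} and \eqref{Opaque}, the fluence of $\tilde g$ during $[0,\bar t\,]$ is $o(1)$. After $\bar t$ we use $\tilde g\leq g$. By \eqref{Absorbed}, $\tilde g$ contributes at most $(\Phi_{k-1}(t)-2.2\,\tau)_++o(1)$ to $\Phi_k(t)$. The contribution of $\cT J_k$ over all times is at most $CT\|J_k\|_0=o(1)$.

For $\cT S_k$ we use polar coordinates for $\bar v$, the variable $Y=s\bar v$, and the second bound in \eqref{Lines}. Its contribution over all times is at most
\[
2\int_0^T\!\!\int_{\RR^2}\frac{\gamma(|Y|)}{|Y|}\iint b_k(t,-Y,a)\,h(t,-Y,p)\Big(\frac{|p-a|}{2\pi}+\frac{|\bar p+\bar a|}2\Big)\,dp\,da\,dY\,dt .
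\]
On the support of $b_k$, the periodization of $\gamma(|Y|)/|Y|$ is at most $(1+o(1))/R$. By \eqref{Budget}, the integral of $b_k\,h\,|p-a|$ over $[0,T]\times\TT^2\times\RR^6$ is at most $\mu_k$.

If $|p|\leq V^{3/4}$, then $|\bar p+\bar a|=o(1)|p-a|$. If $|p|>V^{3/4}$, we use $|\bar p+\bar a|\leq|p-a|+2\vt$. Along each label, the time integral of $L[h\one_{|p|>V^{3/4}}]$ is at most $C\tau/\delta+o(1)$, by \eqref{Compare}, \eqref{Attenuation} and \eqref{SelfDamage}. The term containing $\vt$ is negligible by \eqref{MomentsH}. Altogether, $\cT S_k$ contributes at most
\[
\frac{2\mu_k}R\Big(\frac1{2\pi}+\frac{C\tau}\delta+o(1)\Big)\leq2(1+\delta)\,\tau\Big(1+\frac{C\tau}\delta+o(1)\Big).
\]
For $\tau$ small and then $V$ large, this is less than $2.05\,\tau$, and \eqref{Shielding} follows. The constants $C$ which restrict $\tau$ in Steps 4 and 5 are absolute.
\end{proof}

\section{Proof of Theorem \ref{ThmSlow} and Theorem \ref{ThmStrong}}\label{SecProof}

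We fix $\tau$ as in Proposition \ref{PropShield}. Given $\eps>0$, we choose $\eps'\leq\eps_*$ so small that $\sum_k\eps_k\leq\eps'$ implies $f_0\in\mathcal{B}_\eps$ and $f_\infty\leq Ce^{-|v|^2/4}$. This is possible by \eqref{DataSmall}. Given such $(\eps_k)$, we choose $V_1,V_2,\dots$ successively, so that the family is admissible and $V_k\geq\hat V_k$. We also take $V_k$ so large that, with $U_k=\{|v-V_ke_3|\leq1\}$,
\begin{equation}\label{Tail}
\int_{U_k}\jp v^2f_\infty\,dv\leq\frac{\tau\eps_k}{400}.
\end{equation}

\subsection{The lower bound and proof of Theorem \ref{ThmStrong}}

Consider first a finite family. From $\Phi_0(t)\leq B_0t$ and \eqref{Shielding}, an induction gives
\[
\Phi_k(t)\leq\max\big(B_0t-k\tau/10,\ 2.1\,\tau\big).
\]
Let $k(t)=\lceil1+10B_0t/\tau\rceil$. For $k\geq k(t)$ we have $\Phi_{k-1}(t)\leq2.1\,\tau$, and Proposition \ref{PropShield} yields
\begin{equation}\label{Survival}
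\int_{\TT^2}\int_{U_k}f(t)\,dv\,dy\geq\frac{\tau\eps_k}{20V_k^2},\qquad k(t)\leq k\leq N .
\end{equation}
The balls $U_k$ are disjoint and $\jp v^2\geq V_k^2/4$ on $U_k$. We use \eqref{Survival} and \eqref{Tail}, then the conservation of mass and energy, and then the Cauchy--Schwarz inequality:
\[
\frac\tau{100}\sum_{k\geq k(t)}\eps_k\leq\iint\jp v^2(f-f_\infty)_+=\iint\jp v^2(f_\infty-f)_+\leq\Big(\int\jp v^4f_\infty\,dv\Big)^{1/2}\|f-f_\infty\|_{L^1}^{1/2}.
\]
Hence there is an absolute constant $c_2>0$ such that
\begin{equation}\label{LowerBound}
\|f(t)-f_\infty\|_{L^1}\geq c_2\Big(\sum_{k\geq k(t)}\eps_k\Big)^2,\qquad t\geq0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{ThmStrong}]
Take $N=k(T)$, $\eps_N=\eps'/2$, and $\eps_k=\eps'/(2N)$ for $k<N$. The solution is global by Proposition \ref{PropGlobal}, and \eqref{LowerBound} gives the result with $c_\eps=c_2(\eps'/2)^2$.
\end{proof}

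\subsection{Energy tails}

For an infinite family, we must check that no energy escapes to infinite velocities, either as $N\to\infty$ or as $t\to\infty$.

\begin{lemma}\label{LemTails}
For any finite admissible family, all $K\geq1$ and all $t\geq0$,
\begin{equation}\label{Tail1}
\iint_{|v|\geq2K}|v|^2f(t)\,dv\,dy\leq C(1+t)K^{-1/2}+C\sum_{j:\ V_j>K^{1/8}}\eps_j .
\end{equation}
Moreover, for $2\leq k\leq N$ and $t\in[t_k,t_{k+1}]$,
\begin{equation}\label{Tail2}
\int_t^{t+1}\!\!\iint_{|v|\geq60K}|v|^2f\,dv\,dy\,ds\leq\frac CK+\frac C{V_{k-1}}+C\sum_{j\geq k}\eps_j .
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi(v)=(|v|-K)_+^2$, and let $D\varphi(v,v_*)$ be the mean over $\varsigma$ of $\varphi(v')+\varphi(v'_*)-\varphi(v)-\varphi(v_*)$. Then
\begin{equation}\label{Weak}
\frac d{dt}\iint f\varphi\,dv\,dy=\frac12\iiint|v-v_*|\,f(v)f(v_*)\,D\varphi\,dv\,dv_*\,dy .
\end{equation}

\textbf{Step 1.} As a function of $|v|^2$, $\varphi$ is convex, $1$-Lipschitz, and zero at the origin. Hence
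\[
D\varphi\leq\min(|v|,|v_*|)^2\,\one_{\max(|v|,|v_*|)\geq K/2}.
\]
We estimate the contribution of this upper bound to \eqref{Weak} over a time interval $I$. Its product with $|v-v_*|$ is at most $CK^{-1/2}\jp v^\kappa\jp{v_*}^\kappa$. By \eqref{MomentsH}, collisions between two particles of $h$ thus contribute at most $C|I|K^{-1/2}$. By \eqref{Budget}, collisions which involve $b_j$ contribute at most $CV_j^2\mu_j\leq C\eps_j$.

When $V_j\leq K^{1/8}$ we can do better. The partner then has speed at least $K/2$, so it belongs to $h$, and \eqref{MomentsH} gives the bound
\[
C|I|\,\mu_jV_j^2\,K^{1-\kappa}\,2^jV_j^\kappa\leq C|I|\,\eps_jK^{-1/2}.
\]
The total is at most $C|I|K^{-1/2}+C\sum_{V_j>K^{1/8}}\eps_j$. The integral $\iint f_0\varphi$ obeys the same bound with $|I|=1$. Since $|v|^2\leq4\varphi$ for $|v|\geq2K$, this proves \eqref{Tail1}.

\medskip
\textbf{Step 2.} Let $|v_*|\leq1$ and $|v|\geq60K$. The means of $|v'-v_*|$ and $|v'_*-v_*|$ are equal to $\frac23|v-v_*|$, so the mean of $|v'|+|v_*'|$ is at least $\frac43|v|-\frac{10}3$. Using $\varphi\leq(|\cdot|-K)^2$ and the conservation of energy,
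\[
D\varphi\leq1+K^2-2K\Big(\frac{|v|}3-\frac{10}3\Big)\leq-\frac{K|v|}2 .
\]
We keep this negative term in \eqref{Weak} and use Step 1 for the other pairs:
\[
\int_t^{t+1}\!\!\int_{\TT^2}\Big(\int_\cV f\,dv_*\Big)\Big(\int_{|v|\geq60K}|v|^2f\,dv\Big)\,dy\,ds\leq\frac CK .
\]
By Proposition \ref{PropGlobal}(d), the region $|y|\geq R_k^{1/2}$ contributes at most $C/K$ to \eqref{Tail2}. The region $|v|\geq2V_{k-1}^8$ is controlled by \eqref{Tail1} with $K=V_{k-1}^8$. In the remaining region $f=h$, because the $b_j$ with $j<k$ have vanished and the others are too fast. By \eqref{MomentsH} and the Cauchy--Schwarz inequality, this region contributes at most $CV_{k-1}^2R_k^{1/2}\leq C/V_{k-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmSlow}}

\textbf{Step 1.} We choose the family. Replacing $\omega(t)$ with $\sup_{s\geq t}\min(1,\omega(s))$, we may assume that $\omega$ is non-increasing. Choose a strictly decreasing sequence $\Sigma_k\to0$, with $\Sigma_1\leq\eps'$, such that
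\[
c_2\Sigma_k^2\geq\omega\Big(\frac{\tau(k-2)}{10B_0}\Big)\qquad\text{for all large }k,
\]
and set $\eps_k=\Sigma_k-\Sigma_{k+1}$. Then $c_2\Sigma_{k(t)}^2\geq\omega(t)$ for large $t$. We choose $(V_k)$ as at the beginning of this section. Let $f_0$ be the datum of the infinite family, and let $f^N$ be the strong solution associated with its first $N$ terms.

\medskip
\textbf{Step 2.} We let $N\to\infty$. We have $f^N(0)\to f_0$ in $L^1(\jp v^2dv\,dx)$, and $\cH(f^N(0))\leq\cH(f_0)$. By Theorem \ref{ThmLions}(i), a subsequence converges in $C([0,T];L^1)$, for all $T$, to a renormalized solution $f$ with datum $f_0$ which satisfies the entropy inequality. By \eqref{MomentsH} and \eqref{Budget},
\[
\int_0^T\!\!\iint f^NL[f^N]\,dv\,dy\,dt\leq C(1+T).
\]
By Fatou's lemma, the loss term of $f$ is integrable on $[0,T]\times\TT^3\times\RR^3$. So is the gain term, which has the same integral.

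By \eqref{Tail1}, the energy of $f^N(t)$ is tight, uniformly in $N$. Hence $f$ conserves mass, momentum and energy. The bound \eqref{Survival} passes to the limit for all $k\geq k(t)$. The proof of \eqref{LowerBound} therefore applies to $f$, and $\|f(t)-f_\infty\|_{L^1}\geq\omega(t)$ for large $t$.

\medskip
\textbf{Step 3.} We prove the convergence. By Fatou's lemma, $f$ satisfies \eqref{Tail2} for all $k\geq2$. Thus, for all $K\geq1$,
\[
\limsup_{t\to\infty}\int_t^{t+1}\!\!\iint_{|v|\geq60K}|v|^2f\,dv\,dy\,ds\leq\frac CK .
\]
Let $s_n\to\infty$. By Theorem \ref{ThmLions}(ii), a subsequence of $f(s_n+\cdot)$ converges in $C([0,1];L^1)$ to a Maxwellian independent of $(t,x)$. By the last bound, this Maxwellian has the mass, momentum and energy of $f_0$, so it is $f_\infty$. Since the sequence $(s_n)$ is arbitrary, $f(t)\to f_\infty$ in $L^1$. \qed

\end{document}
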